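\documentclass[letterpaper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{corl}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title{Large spectral gaps for the Laplacian on forms of all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed orientable manifold of dimension at least three carries metrics of unit volume for which the first positive eigenvalue of the Hodge Laplacian is arbitrarily large in all degrees at once. This settles the case of $1$-forms in Tanno's problem, which the theorems of Colbois--Dodziuk and Gentile--Pagliara left open.

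The same construction gives, for every $n\geq3$, a complete metric on $\R^n$ whose Hodge Laplacian has compact resolvent and trivial kernel in every degree. The zero-in-the-spectrum question therefore has a negative answer already on $\R^3$.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M^n,g)$ be a connected complete Riemannian manifold, and let $\Delta=d\delta+\delta d$ be its Hodge Laplacian. We write $\sigma(k,\Delta)$ for the $L^2$ spectrum on $k$-forms. When $M$ is closed this set is discrete, and we denote its least positive element by $\lambda_{1,k}(M,g)$.

On a closed orientable surface, $\lambda_{1,0}\cdot\Vol$ is bounded in terms of the genus, by the theorems of Hersch \cite{Her} and Yang--Yau \cite{YY}. Berger \cite{Ber} asked whether $\lambda_{1,0}\cdot\Vol^{2/n}$ is bounded on a given manifold of higher dimension, and Tanno \cite{Tan} asked the same question for $k$-forms. Colbois and Dodziuk \cite{CD} showed that there is no bound for $k=0$ and $n\geq 3$. Gentile and Pagliara \cite{GP} showed that there is none for $2\leq k\leq n-2$. See also \cite{Gue,AT2}. To our knowledge the case $k=1$ has remained open.

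The difficulty is that the positive spectrum on $1$-forms contains the one on functions. The metrics of \cite{GP} owe their volume to a long cylinder, on which functions have small eigenvalues. Moreover, on an orientable manifold of dimension three or four, $\lambda_{1,1}$ is the least positive eigenvalue over all degrees.

Our first result is the following.

\begin{thm}\label{thmA}
Let $M$ be a closed connected manifold of dimension $n\geq3$, and let $A>0$. If $M$ is orientable, then it has a smooth metric $g$ such that
\[
\Vol(M,g)=1\qquad\text{and}\qquad \lambda_{1,k}(M,g)\geq A\quad\text{for all } 0\leq k\leq n.
\]
If $M$ is not orientable, the same holds for all $0\leq k\leq n-2$, and in particular for $k=1$.
\end{thm}

The noncompact counterpart of Tanno's problem is the zero-in-the-spectrum question, which asks whether $0\in\sigma(k,\Delta)$ for at least one $k$. Lott's survey \cite{Lott} shows that this is true for every complete surface, and considers the question for universal covers and for topologically tame manifolds. Farber and Weinberger \cite{FW} found counterexamples among universal covers of closed manifolds of dimension at least six (see also \cite{HRS}). Their examples are not contractible. We show that neither topology nor high dimension is needed.

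\begin{thm}\label{thmB}
For every $n\geq3$ there is a complete smooth metric on $\R^n$ whose Hodge Laplacian has compact resolvent and trivial kernel in every degree. In particular, for all $0\leq k\leq n$ the essential spectrum on $k$-forms is empty and $0\notin\sigma(k,\Delta)$.
\end{thm}

For functions alone, empty essential spectrum goes back to Donnelly and Li \cite{DL}. We will deduce Theorem \ref{thmB} from a three-dimensional statement.

\begin{thm}\label{thmC}
There are a constant $c>0$ and a complete smooth metric on $\R^3$, of the form $dt^2+h_t$ on the end $S^2\times[1,\infty)$, such that $\sigma(k,\Delta)\subset[c,\infty)$ for $0\leq k\leq3$.
\end{thm}

Like Charalambous and Lu \cite{CL}, we split $\Delta$ into its two parts and work with forms of low regularity. Their generalized Weyl criterion compares test forms only after a resolvent has been applied, so that little regularity is required of them. By treating $\delta d$ and $d\delta$ separately, they control the spectrum on forms without differentiating the metric \cite[Lemma 5.1, Theorem 5.2]{CL}. This extends the work of Dodziuk \cite{Dod} on compact manifolds. In Section \ref{S2} we prove a one-sided estimate of a similar kind, in which the metrics may be discontinuous and may degenerate.

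The new geometric ingredient is in Section \ref{S3}. We would like the spheres $(S^2,h_t)$ to have large area and a uniform spectral gap. Hersch's theorem forbids this for each single $t$, but we can achieve it on average. We put almost all of the area on $N$ discs, each of area about $1/R$, and attach each disc by a neck of conformal modulus $R$. As $t$ increases, the conformal structure is pulled back by a rapid succession of diffeomorphisms which permute the discs. This removes the small eigenvalues on functions.

The diffeomorphisms braid the discs, and their effect on $1$-forms is recorded by symmetric $N\times N$ matrices. We need these to have norm $O(R)$. Dehn twists alter such a matrix by an arbitrary symmetric integer matrix, and random rounding then reduces its norm to $O(\sqrt N)$. We may therefore take $R=\sqrt N$, and the area $N/R$ tends to infinity.

In Section \ref{S4} we turn these estimates into Poincar\'e inequalities in dimension three. Theorems \ref{thmB} and \ref{thmC} are proved in Section \ref{S5}, and Theorem \ref{thmA} in Section \ref{S6}. Throughout, $C$ denotes a positive constant which may change from line to line, but which never depends on the indices $j$ and $J$ introduced below.

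\section{A Criterion for Rough Metrics}\label{S2}

A \emph{rough metric} is a measurable Riemannian metric which, on each compact set, is bounded above and below by smooth metrics. All forms are real, and $d$ is taken in the sense of distributions in the interior of the manifold.

In this section $M^n$ is compact, possibly with boundary, and $\|\cdot\|_o$ is the $L^2$ norm of a fixed smooth metric. An $L^2$ form is \emph{exact} if it has an $L^2$ primitive. We recall from Hodge theory \cite{Sch} that the exact forms are a closed subspace of $L^2$, and that on this subspace $d$ has a bounded linear right inverse $G$ with values in $H^1$. In particular, $G$ is compact as an operator into $L^2$.

\begin{Def}
For a rough metric $g$ and $1\leq k\leq n$, let $P_k(M,g)$ be the least constant $P$ such that every exact $k$-form $\omega$ has a primitive $\alpha$ with $\|\alpha\|_g\leq P\|\omega\|_g$. We set $P_0=P_{n+1}=0$.
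\end{Def}

Suppose that $M$ is closed and $g$ is smooth. The primitive of least norm is the coexact one. Hence $P_k^{-2}$ is the least eigenvalue on exact $k$-forms, and also on coexact $(k-1)$-forms (cf. \cite{Dod}). It follows that
\begin{equation}\label{eig}
\lambda_{1,k}=\max(P_k,P_{k+1})^{-2}.
\end{equation}
If $M$ is also oriented, the Hodge star gives
\begin{equation}\label{dual}
P_k=P_{n+1-k}.
\end{equation}

The next lemma plays the role of \cite[Theorem 5.2]{CL}. The test forms only converge weakly, and we compare them after applying $G$.

\begin{lem}\label{lemSC}
Let $g_i$ be rough metrics on $M$, and let $a,b>0$. Assume the following.
\begin{enumerate}[(i)]
\item For all $i$, we have $\|\cdot\|_o\leq b\|\cdot\|_{g_i}$ on $k$-forms and $\|\cdot\|_{g_i}\leq b\|\cdot\|_o$ on $(k-1)$-forms.
\item If $\omega$ is the weak limit, along a subsequence, of exact $k$-forms $\omega_i$ with $\|\omega_i\|_{g_i}\leq1$, then $\omega$ has an $L^2$ primitive $\alpha$ with $\limsup_i\|\alpha\|_{g_i}\leq a$.
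\end{enumerate}
Then $\limsup_iP_k(M,g_i)\leq a$.
\end{lem}

\begin{proof}
Otherwise there are $a'>a$ and, along a subsequence, exact forms $\omega_i$ with $\|\omega_i\|_{g_i}=1$ all of whose primitives have $g_i$-norm at least $a'$. By (i) we may assume that $\omega_i$ converges weakly to some $\omega$. Take $\alpha$ as in (ii). Then $\alpha+G(\omega_i-\omega)$ is a primitive of $\omega_i$. Since $G$ is compact, $\|G(\omega_i-\omega)\|_{g_i}\leq b\|G(\omega_i-\omega)\|_o\to0$. This is a contradiction.
\end{proof}

\begin{corl}\label{corSm}
Let $g$ be a rough metric on $M$, and let $b\geq1$. If a rough metric $g'$ satisfies $b^{-1}g\leq g'\leq bg$ and is sufficiently close to $g$ in $L^1$, then $P_k(M,g')\leq2P_k(M,g)$ for all $k$, and the two volumes differ by a factor of at most $2$.
\end{corl}

\begin{proof}
It suffices to consider a sequence $g_i$ of such metrics which converges to $g$ almost everywhere. By dominated convergence, the volumes converge and $\|\alpha\|_{g_i}\to\|\alpha\|_g$ for every $L^2$ form $\alpha$. If $\omega_i\to\omega$ weakly and $\|\omega_i\|_{g_i}\leq1$, then
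\[
\|\omega\|_g^2=\lim\,(\omega_i,\omega)_{g_i}\leq\|\omega\|_g .
\]
Thus $\|\omega\|_g\le1$, and Lemma \ref{lemSC} applies with $a=P_k(M,g)$.
\end{proof}

In particular, the corollary applies to sufficiently fine mollifications of $g$.

\section{Averaging Conformal Structures on the Sphere}\label{S3}

Let $S=\mathbb C\cup\{\infty\}$. The $L^2$ norm of a $1$-form on $S$ depends only on the conformal structure. In this section $\|\cdot\|$ refers to the standard one.

Let $D(\rho)=\{|z|\leq\rho\}$ and $D=D(1)$. Define the similarities
\[
\psi_m(z)=\frac m{40}+\frac z{400},\qquad m=1,\dots,16.
\]
For a word $w=m_1\cdots m_j$ of length $|w|=j$ we set
\[
\psi_w=\psi_{m_1}\circ\cdots\circ\psi_{m_j},\qquad D_w(\rho)=\psi_w(D(\rho)),\qquad D_w=D_w(1).
\]
The sixteen discs $D_m(3)$ are disjoint and lie in the interior of $D$.

Fix a smooth $2$-form $\Theta$ of integral one, supported in a small disc about $-1/2$. Choose smooth $1$-forms $\theta,\tau_1,\dots,\t�u_{16}$ on $\mathbb C$ as follows, where $\Theta_w=(\psi_w)_*\Theta$ and $\theta_w=(\psi_w)_*\theta$.
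\begin{enumerate}
\item $d\theta=\Theta$. Moreover $\theta=\frac1{2\pi}d\arg z$ for $|z|\geq9/10$, and $\theta=0$ on every $D_m(3)$.
\item $d\tau_m=\Theta_m-\Theta$, and $\tau_m$ has compact support in the interior of $D$. Moreover $\tau_m=\theta_m$ on $D_m(3)$, and $\tau_m=0$ on $D_{m'}(3)$ for $m'\neq m$.
\end{enumerate}
To obtain these, start from any primitives, compactly supported in case (2). Near each set on which a form is prescribed the discrepancy is exact, and we subtract the differential of a cut-off potential. Finally, by antisymmetrizing, we may assume that $\Theta$, $\theta$ and the $\tau_m$ change sign under pull-back by $z\mapsto\bar z$. We set $\tau_{wm}=(\psi_w)_*\tau_m$.

Now fix $j\geq1$, and let
\[
N=16^j,\qquad R=4^j=\sqrt N,\qquad K_j=\bigcup_{|w|=j}D_w,\qquad V=\Big\{x\in\R^N:\sum_{|w|=j}x_w=0\Big\}.
\]
Unless stated otherwise, $w$ runs over the words of length $j$. Let $\mu_j$ be the area form on $K_j$ such that each $\psi_w^*\mu_j$ is $1/R$ times the Euclidean area form of $D$. Its total area is $4^j\pi$. For a $2$-form $\omega=f\mu_j$ supported in $K_j$, we write
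\begin{equation}\label{munorm}
\|\omega\|_{\mu_j}^2=\int_{K_j}f^2\mu_j=R\sum_w\|\psi_w^*\omega\|^2_{L^2(D)}.
\end{equation}

Let $\gamma$ be the measurable conformal structure which is standard outside the \emph{necks} $D_w(3)\setminus D_w(2)$, and which on each neck is given by $R^2d\rho^2+d\phi^2$. Here $\rho e^{i\phi}=\psi_w^{-1}(z)$. Each neck is thus a cylinder of length $R$ and circumference $2\pi$.

For $x\in V$ and a word $v$ with $|v|\leq j$, let $x(v)$ be the sum of the $x_w$ over the words $w$ that begin with $v$. Define
\[
Bx=B^{(j)}x=\sum_{1\leq|v|\leq j}x(v)\,\tau_v .
\]

\begin{lem}\label{lemB}
For $x,x'\in V$ we have $dBx=\sum_wx_w\Theta_w$, and $Bx=x_w\theta_w$ on $D_w(3)$. Moreover,
\[
\int_SBx\wedge Bx'=0,\qquad \|Bx\|_\gamma^2\leq CR|x|^2+C\sum_{1\leq|v|\leq j}x(v)^2 .
\]
\end{lem}

\begin{proof}
The sum defining $dBx$ telescopes, and the coefficient of $\Theta$ is $-\sum x_w=0$. By (1) and (2), the only $\tau_v$ with $|v|\leq j$ which does not vanish on $D_w(3)$ is $\tau_w$, and it equals $\theta_w$ there. The form $Bx\wedge Bx'$ is invariant under the orientation-reversing map $z\mapsto\bar z$, so its integral vanishes.

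At a given point, let $u$ be the longest word of length less than $j$, possibly empty, whose disc contains the point. By (1) and (2), only $\tau_u$ and the sixteen forms $\tau_{um}$ can be nonzero there. The norms $\|\tau_v\|$ are bounded, by conformal invariance. Hence $\|Bx\|^2\leq C\sum x(v)^2$. Finally, the necks contribute $R|x|^2/2\pi$ to $\|Bx\|_\gamma^2$.
\end{proof}

For each permutation $s$ of the $N$ words, choose an orientation-preserving diffeomorphism $\Phi_s$ of $S$ such that $\Phi_s\circ\psi_w=\psi_{s(w)}$ on $D(3)$ for all $w$. Set
\[
\gamma_s=\Phi_s^*\gamma,\qquad B_sx=\Phi_s^*\big(B(sx)\big),\qquad\text{where }(sx)_{s(w)}=x_w .
\]
On every $D_w(3)$ we have $\gamma_s=\gamma$ and $B_sx=Bx$. Also $dB_sx=dBx$ and $\int B_sx\wedge B_sx'=0$. We write $\|\cdot\|_s$ for the norm of $\gamma_s$, and $\E$ for the average over all $s$.

Since $\sum x_w=0$, the sum of $p$ randomly chosen distinct coordinates of $x$ has second moment $\frac{p(N-p)}{N(N-1)}|x|^2\leq\frac pN|x|^2$. Therefore $\E\sum_v(sx)(v)^2\leq j|x|^2$, and Lemma \ref{lemB} gives
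\begin{equation}\label{avgB}
\E\,\|B_sx\|_s^2\leq CR|x|^2 .
\end{equation}

The form $B_sx-Bx$ is closed and vanishes on every $D_w(3)$. Hence
\[
B_sx-Bx=dF_s
\]
for a smooth function $F_s$ which is constant on each $D_w(3)$. We normalize $F_s$ so that these constants sum to zero, and denote them by $(\Lambda_sx)_w$. This defines a linear map $\Lambda_s:V\to V$.

\begin{lem}\label{lemTwist}
The diffeomorphisms $\Phi_s$ can be chosen so that $\|\Lambda_s\|\leq5R$ for every $s$.
\end{lem}

\begin{proof}
By Stokes' theorem,
\[
\langle\Lambda_sx,x'\rangle=\int F_s\,dBx'=-\int B_sx\wedge Bx'.
\]
The wedge product of the exact forms $B_sx-Bx$ and $B_sx'-Bx'$ has integral zero. Expanding it, we get $\int B_sx\wedge Bx'=\int B_sx'\wedge Bx$. Thus $\Lambda_s$ is symmetric.

Let $I$ be a set of one or two words, and let $x_I=\sum_{w\in I}x_w$. Take an annulus in $S\setminus\bigcup D_w(3)$ which separates the discs indexed by $I$ from the others. In coordinates on this annulus, a Dehn twist has the form $T(r,\phi)=(r,\phi+2\pi b(r))$, where $b$ goes from $0$ to $1$. There we can write $B_sx=\pm x_I\,d\phi/2\pi+df$, so that
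\[
T^*B_sx-B_sx=d\big(\pm x_I\,b+f\circ T-f\big).
\]
The function $f\circ T-f$ vanishes near the boundary of the annulus. Consequently, replacing $\Phi_s$ by $\Phi_s\circ T$ or by $\Phi_s\circ T^{-1}$ changes $\langle\Lambda_sx,x\rangle$ by $x_I^2$, with either sign. The forms $x_w^2$ and $(x_w+x_{w'})^2$ generate the group of all forms $\langle Zx,x\rangle$ with $Z$ a symmetric integer matrix.

It remains to show that every real symmetric $N\times N$ matrix $\Lambda$ is within $5\sqrt N$ of such a $Z$ in operator norm. We use randomized rounding \cite{RT} and the usual net argument. Round the diagonal entries to nearest integers. Round the entries above the diagonal up or down, independently and with errors of mean zero. Let $Y$ be the symmetric matrix of the off-diagonal errors.

For a unit vector $x$, the terms $2Y_{ab}x_ax_b$ with $a<b$ range over intervals whose squared lengths sum to at most $2$. By Hoeffding's inequality,
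\[
\mathrm{Prob}\big(|\langle Yx,x\rangle|>2\sqrt N\big)\leq2e^{-4N}.
\]
The unit sphere has a $\frac14$-net of at most $9^N$ points, and $\|Y\|$ is at most twice the maximum of $|\langle Yx,x\rangle|$ over this net. Since $2\cdot9^Ne^{-4N}<1$, some outcome has $\|Y\|\leq4\sqrt N$. For this outcome $\|\Lambda-Z\|\leq4\sqrt N+\frac12$.
\end{proof}

We fix such a choice of the $\Phi_s$. Estimate \eqref{avgB} holds regardless of this choice.

Let $\cX_j$ be the space of $L^2$ $1$-forms on $S$ which are closed on $S\setminus K_j$. It is a closed subspace of $L^2$, and it contains
\[
\cN_j=\{df: f\in H^1(S),\ f=0\text{ on }K_j\}.
\]
For $\xi\in\cX_j$, let $x=x(\xi)\in V$ be the vector of periods of $\xi$ on small loops around the discs $D_w$. On $S\setminus K_j$ we then have $\xi-Bx=dF$ with $F\in H^1(S\setminus K_j)$. Let $y_w$ be the mean of $F$ over $\partial D_w$, and normalize $F$ so that $y=y(\xi)\in V$. Both $x$ and $y$ are bounded linear maps on $\cX_j$. We define a seminorm by
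\[
[\xi]_j^2=R\,|x(\xi)|^2+R^{-1}|y(\xi)|^2+\|\xi\|_{\rm loc}^2,
\]
where $\|\xi\|_{\rm loc}$ is the $L^2$ norm over $\bigcup D_w(2)$. The latter is the same for all the structures $\gamma_s$ as for the standard one. Applying the Cauchy--Schwarz inequality on the necks, we get
\begin{equation}\label{neck}
R\,|x(\xi)|^2+\|\xi\|_{\rm loc}^2\leq C\|\xi\|_s^2\qquad\text{for every }s.
\end{equation}

The key result of this section is the following.

\begin{prop}\label{propAvg}
The following estimates hold with $C$ independent of $j$.
\begin{enumerate}[(a)]
\item For every $\xi\in\cX_j$ there are forms $\xi^s\in\xi+\cN_j$ with $\E\,\|\xi^s\|_s^2\leq C[\xi]_j^2$.
\item For every family of forms $\eta^s\in\cX_j$ we have $[\E\,\eta^s]_j^2\leq C\,\E\,\|\eta^s\|_s^2$.
\item Every $L^2$ $2$-form $\omega$ supported in $K_j$ with $\int\omega=0$ has a primitive $\beta\in\cX_j$ with $[\beta]_j\leq C\|\omega\|_{\mu_j}$.
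\item Let $\xi\in\cX_{j+1}\subset\cX_j$, and let $x'$ be its vector of periods around the discs of $K_{j+1}$. Then $[\xi]_{j+1}^2\leq C\big([\xi]_j^2+R|x'|^2\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with a decomposition of $\xi\in\cX_j$. Let $\chi_w$ equal $1$ on $D_w(2)$, equal $3-\rho$ on the surrounding neck, and vanish elsewhere. Then $\|d\chi_w\|_s^2=2\pi/R$. Fix a cut-off function $\kappa$ which equals $1$ near $D$ and is supported in the interior of $D(2)$, and let $\kappa_w=\kappa\circ\psi_w^{-1}$. Define
\[
\zeta=\xi-Bx\quad\text{on }K_j,\qquad\quad \zeta=\sum_wd\big(\kappa_w(F-y_w)\big)\quad\text{on }S\setminus K_j .
\]
The Poincar\'e and trace inequalities on the fixed annulus $D(2)\setminus D$ give
\[
\|\zeta\|_s=\|\zeta\|_{\rm loc}\leq C(\|\xi\|_{\rm loc}+|x|).
\]
Set
\begin{equation}\label{decomp}
\xi^s=B_sx+\sum_w(y-\Lambda_sx)_w\,d\chi_w+\zeta .
\end{equation}
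On $K_j$ we have $\xi^s=\xi$. On $S\setminus K_j$ the difference $\xi-\xi^s$ is the differential of
\[
F-F_s-\sum_w(y-\Lambda_sx)_w\chi_w-\sum_w\kappa_w(F-y_w),
\]
and this function has zero trace on $\partial K_j$. Hence $\xi^s\in\xi+\cN_j$.

(a) By \eqref{decomp} and Lemma \ref{lemTwist},
\[
\|\xi^s\|_s^2\leq C\big(\|B_sx\|_s^2+R^{-1}|y|^2+R|x|^2+\|\xi\|_{\rm loc}^2\big).
\]
We average over $s$ and apply \eqref{avgB}.

(b) Let $x'\in V$. Since $dB_sx'$ is supported in $K_j$, we have $\int\nu\wedge B_sx'=0$ for all $\nu\in\cN_j$. Also $\int d\chi_w\wedge B_sx'=-x'_w$. Thus \eqref{decomp} gives
\[
\int\xi\wedge B_sx'=-\langle y-\Lambda_sx,x'\rangle+\int\zeta\wedge B_sx'.
\]
The last integral is at most $C\|\zeta\|_{\rm loc}|x'|$ in absolute value. By Lemma \ref{lemTwist} and \eqref{neck}, it follows that
\[
|\langle y(\xi),x'\rangle|\leq C\|\xi\|_s\big(\|B_sx'\|_s+\sqrt R\,|x'|\big)
\]
for every $\xi\in\cX_j$ and every $s$. We apply this to $\xi=\eta^s$ and average. The Cauchy--Schwarz inequality and \eqref{avgB} yield $|y(\E\,\eta^s)|^2\leq CR\,\E\,\|\eta^s\|_s^2$. The other two terms of the seminorm are controlled by \eqref{neck}.

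(c) Let $x_w=\int_{D_w}\omega$. The form $\psi_w^*\omega-x_w\Theta$ has integral zero on $D$. Solve the Neumann problem on $D$ with this datum, rotate the differential of the solution by the Hodge star, and extend it by zero. This gives a primitive $\beta_w$ which is supported in $D$ and satisfies $\|\beta_w\|\leq C\|\psi_w^*\omega\|_{L^2(D)}$. Put $\beta=Bx+\sum(\psi_w)_*\beta_w$. Then $d\beta=\omega$, $x(\beta)=x$ and $y(\beta)=0$. The estimate follows from \eqref{munorm}.

(d) Let $F'$ and $y'$ be the data of $\xi$ at level $j+1$. Since $x_w=\sum_mx'_{wm}$, we have
\[
B^{(j+1)}x'=B^{(j)}x+\sum_{w,m}x'_{wm}\tau_{wm},
\]
and the last sum is supported in $K_j$. Hence $F'=F+c$ on $S\setminus K_j$, for a constant $c$. We apply the Poincar\'e and trace inequalities to $F'\circ\psi_w$ on the fixed domain $D(2)\setminus\bigcup_m D_m$. This gives
\[
\sum_m|y'_{wm}-y_w-c|^2\leq C\Big(\|\xi\|^2_{L^2(D_w(2))}+\sum_m|x'_{wm}|^2\Big).
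\]
The coordinates of $y'$ sum to zero, so $|y'|^2\leq\sum|y'_{wm}-c|^2\leq C(|y|^2+\|\xi\|_{\rm loc}^2+|x'|^2)$. Since $D_{wm}(2)\subset D_w(2)$, this proves (d).
\end{proof}

\section{A Localization Theorem}\label{S4}

We write $\R^3=E_0\cup E_1\cup E_2\cup\cdots$, where $E_0$ is a closed ball and $E_j=S\times[j,j+1]$ for $j\geq1$. We call $E_j$ a \emph{slab}, and $A_j=E_j\cup E_{j+1}$ a \emph{block}. We will first prove uniform Poincar\'e inequalities on the blocks, and then show that they imply global ones.

On $E_j$ we use the objects of Section \ref{S3} at level $j$. Choose an integer $L_j$ such that $\|\cdot\|_s^2\leq L_j\|\cdot\|_{s'}^2$ for all permutations $s,s'$. Divide $[j,j+1]$ into $L_j$ equal intervals, which we call \emph{cycles}. Let $s(t)$ be a step function which, during each cycle, runs through all the permutations and then through all of them again in reverse order, with steps of equal length.

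Given $0<\eps_j\leq1$, let $h_t$ be the rough metric on $S$ whose conformal class is $\gamma_{s(t)}$, and whose area form $m_j$ is
\[
m_j=\mu_j\quad\text{on }K_j,\qquad\quad m_j=\eps_j\,dA\quad\text{on }S\setminus K_j .
\]
Here $dA$ is the round area form. Set $g=dt^2+h_t$ on $E_j$. This rough metric is invariant under the reflection $t\mapsto2j+1-t$, and
\begin{equation}\label{vol}
C^{-1}4^j\leq\Vol(E_j)\leq C4^j .
\end{equation}
Let $d_S$ be the exterior derivative on $S$. On $E_j$, the norms of a $1$-form and of a $2$-form are
\begin{equation}\label{norms}
\begin{split}
\|\xi_t+v_t\,dt\|_g^2&=\int_j^{j+1}\Big(\|\xi_t\|_{s(t)}^2+\int_Sv_t^2\,m_j\Big)dt,\\
\|\omega_t+dt\wedge\eta_t\|_g^2&=\int_j^{j+1}\Big(\|\eta_t\|_{s(t)}^2+\int_S(\omega_t/m_j)^2\,m_j\Big)dt .
\end{split}
\end{equation}

\begin{lem}\label{lem2}
If $\eps_j$ and $\eps_{j+1}$ are sufficiently small, then $P_2(A_j,g)\leq C$.
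\end{lem}

\begin{proof}
We apply Lemma \ref{lemSC} along an arbitrary sequence of parameters with $\eps_j,\eps_{j+1}\to0$. By \eqref{norms}, the norm of a $2$-form increases and the norm of a $1$-form decreases when the parameters decrease. Hence hypothesis (i) holds.

Let $\omega=\omega_t+dt\wedge\eta_t$ be a weak limit as in hypothesis (ii). It is exact. For $l=j,j+1$ and almost every $t\in[l,l+1]$, the form $\omega_t$ is supported in $K_l$, and
\begin{equation}\label{unit}
\int_l^{l+1}\big(\|\eta_t\|_{s(t)}^2+\|\omega_t\|_{\mu_l}^2\big)dt\leq1 .
\end{equation}
Exactness implies that $\partial_t\omega_t=d_S\eta_t$ in the sense of distributions, and that $\int_S\omega_t=0$. We take $t\mapsto\omega_t$ to be continuous with values in $H^{-1}(S)$. The support condition then holds for every $t$.

Choose $t_l\in(l,l+1)$ with $\|\omega_{t_l}\|_{\mu_l}\leq1$. Let $\beta$ be the primitive of $\omega_{t_j}$ given by Proposition \ref{propAvg}(c), and set
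\[
\xi_t=\beta+\int_{t_j}^t\eta_r\,dr,\qquad j\leq t\leq j+2 .
\]
Then $d_S\xi_t=\omega_t$. Regarded as a $1$-form on $A_j$, $\xi$ is therefore a primitive of $\omega$. For $t\in[l,l+1]$ we have $\xi_t\in\cX_l$, and so $\eta_t\in\cX_l$ for almost all such $t$.

We claim that
\begin{equation}\label{claim}
[\xi_t]_l\leq C\qquad\text{for }t\in[l,l+1],\quad l=j,j+1 .
\end{equation}
For $t<t'$ in $[l,l+1]$, let $\eta^s$ be $(16^l)!$ times the integral of $\eta_r$ over $\{r\in[t,t']:s(r)=s\}$. This set has measure at most $1/(16^l)!$. Hence $\xi_{t'}-\xi_t=\E\,\eta^s$, and $\E\,\|\eta^s\|_s^2\leq1$ by \eqref{unit}. Proposition \ref{propAvg}(b) gives
\begin{equation}\label{osc}
[\xi_{t'}-\xi_t]_l\leq C .
\end{equation}
Since $[\beta]_j\leq C$, this proves \eqref{claim} for $l=j$.

At level $j+1$, the periods of $\xi_{t_{j+1}}$ are the integrals of $\omega_{t_{j+1}}$ over the discs. By \eqref{munorm} they satisfy $4^{j+1}|x'|^2\leq C$. By \eqref{osc}, the same bound holds for the periods of $\xi_t$ at $t=j+1$. Proposition \ref{propAvg}(d) now gives $[\xi_t]_{j+1}\leq C$ at $t=j+1$. A last application of \eqref{osc} proves the claim.

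Next we correct $\xi$ away from the discs. Let $I\subset[l,l+1]$ be a cycle, with left endpoint $a$. For $t\in I$ and any $s$, the choice of $L_l$ gives
\[
\|\xi_t-\xi_a\|_s^2\leq\frac1{L_l}\int_I\|\eta_r\|_s^2\,dr\leq\int_I\|\eta_r\|_{s(r)}^2\,dr\leq1 .
\]
Apply Proposition \ref{propAvg}(a) to $\xi_a$. We obtain functions $f_t\in H^1(S)$, vanishing on $K_l$ and independent of $t$ on each step, such that
\[
\int_I\|\xi_t+d_Sf_t\|_{s(t)}^2\,dt\leq C|I| .
\]
Multiply $f_t$ by a smooth function of $t$ which vanishes near the endpoints of the steps and is sufficiently close to $1$ in $L^2$. The estimate persists with $2C$ in place of $C$, and the resulting function $f$ belongs to $H^1(A_j)$.

Now $\alpha=\xi+df$ is an $L^2$ primitive of $\omega$, and its $dt$-component vanishes on $K_l\times[l,l+1]$. By \eqref{norms}, this component contributes nothing to the norm in the limit $\eps_j,\eps_{j+1}\to0$. Summing over the cycles, we get $\limsup\|\alpha\|_g\leq C$. Hypothesis (ii) holds, and the lemma follows.
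\end{proof}

\begin{lem}\label{lem1}
If $\eps_j$ and $\eps_{j+1}$ are sufficiently small, then $P_1(E_j,g)\leq C$ and $P_1(A_j,g)\leq C$.
\end{lem}

\begin{proof}
Let $u\in H^1(E_j)$ with $\|du\|_g\leq1$, and write $u_t=u(\cdot,t)$. Let $\bar u=\int_j^{j+1}u_t\,dt$, and let $c$ be the $\mu_j$-mean of $\bar u$ over $K_j$.

We apply parts (c) and (a) of Proposition \ref{propAvg} to the form $\omega=(\bar u-c)\mu_j$, extended by zero. This gives primitives $\beta^s$ of $\omega$ with $\E\,\|\beta^s\|_s^2\leq C\|\omega\|_{\mu_j}^2$. Therefore
\[
\|\omega\|_{\mu_j}^2=\int_j^{j+1}\!\!\int_Su_t\,\omega\,dt=-\int_j^{j+1}\!\!\int_Sd_Su_t\wedge\beta^{s(t)}\,dt\leq C\|\omega\|_{\mu_j}.
\]
Thus $\int_{K_j}(\bar u-c)^2\mu_j\leq C$. Integrating $\partial_tu$ along the vertical segments over $K_j$, we get
\begin{equation}\label{onK}
\int_{K_l}(u_t-c)^2\mu_l\leq C\qquad\text{for }t\in[l,l+1]
\end{equation}
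with $l=j$.

Suppose that $u$ is defined on all of $A_j$, with $\|du\|_g\leq1$ there. We have $K_{j+1}\subset K_j$, and $\mu_{j+1}\leq400^2\mu_j$ on $K_{j+1}$. Integrating along the vertical segments over $K_{j+1}$, we obtain \eqref{onK} for $l=j+1$ as well, with the same $c$.

Finally, for each $l$ there is a constant $b_l$ such that
\[
\int_Sv^2\,dA\leq b_l\Big(\|d_Sv\|_s^2+\int_{K_l}v^2\mu_l\Big)
\]
for all $v\in H^1(S)$ and all $s$. We apply this to $v=u_t-c$. If $\eps_l\leq1/b_l$, then the part of $E_l$ outside $K_l\times[l,l+1]$ contributes at most $C$ to $\|u-c\|_g^2$.
\end{proof}

Each $\eps_j$ is subject to finitely many smallness conditions, so we can fix all of these parameters at once. We extend $g$ to $E_0$ by any smooth metric. After enlarging $C$ to account for the single block $A_0$, we have
\begin{equation}\label{blocks}
P_1(E_{j+1})+P_1(A_j)+P_2(A_j)\leq C\qquad\text{for all }j\geq0 .
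\end{equation}

Let $M_J=E_0\cup\cdots\cup E_J$ and $M_\infty=\R^3$. The next proof uses a Mayer--Vietoris argument in the manner of McGowan \cite{McG}.

\begin{thm}\label{thmLoc}
Let $g$ be a rough metric on $\R^3$ which has the form $dt^2+h_t$ outside $E_0$ and satisfies \eqref{vol} and \eqref{blocks}. Then the following hold on $M_J$ for $2\leq J\leq\infty$, with $C$ independent of $J$.
\begin{enumerate}[(a)]
\item If $u$ is locally in $H^1$ and $du\in L^2$, then $\|u-c\|_g\leq C\|du\|_g$ for some constant $c$.
\item Every closed $L^2$ $2$-form $\omega$ has a primitive $\alpha$ with $\|\alpha\|_g\leq C\|\omega\|_g$.
\end{enumerate}
\end{thm}

\begin{proof}
We indicate by a subscript the set over which a norm is taken.

(a) For $0\leq j<J$ choose $c_j$ with $\|u-c_j\|_{A_j}\leq C\|du\|_{A_j}$. Comparing consecutive constants on the common slab and using \eqref{vol}, we get
\[
\sum_j4^j|c_{j+1}-c_j|^2\leq C\|du\|_g^2 .
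\]
Let $c=c_{J-1}$ if $J$ is finite, and $c=\lim c_j$ otherwise. Then
\[
2^j|c_j-c|\leq\sum_{i\geq j}2^{j-i}\cdot2^i|c_{i+1}-c_i| .
\]
Young's inequality gives $\sum4^j|c_j-c|^2\leq C\|du\|_g^2$. Together with \eqref{vol}, this proves (a).

(b) Each block lies in a compact ball, on which $\omega$ is exact. Choose primitives $\alpha_j$ on $A_j$ with $\|\alpha_j\|_{A_j}\leq C\|\omega\|_{A_j}$. For $1\leq j<J$ the slab $E_j$ is simply connected. Hence
\[
\alpha_{j-1}-\alpha_j=df_j\quad\text{on }E_j,\qquad \|f_j\|_{E_j}\leq C\|\alpha_{j-1}-\alpha_j\|_{E_j}.
\]
Fix a smooth function $\chi$ on $[0,1]$ which equals $1$ near $0$ and vanishes near $1$. Define
\[
\alpha=\alpha_j+d\big(\chi(t-j)f_j\big)\quad\text{on }E_j,\qquad1\leq j<J.
\]
Set $\alpha=\alpha_0$ on $E_0$, and $\alpha=\alpha_{J-1}$ on $E_J$ if $J$ is finite. Then $\alpha=\alpha_{j-1}$ on both sides of $\{t=j\}$, so $d\alpha=\omega$. Since $|dt|=1$ and each slab lies in at most two blocks, the estimate follows by summation.
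\end{proof}

\section{The Noncompact Case: Euclidean Space}\label{S5}

\begin{proof}[Proof of Theorem \ref{thmC}]
Mollify the family $h_t$ of Section \ref{S4} in all variables, using a locally finite partition of unity. On each block, the mollified metric is comparable to $g$ with constants that do not depend on the mollification radii. By Corollary \ref{corSm}, if these radii decrease fast enough with $j$, then \eqref{vol} and \eqref{blocks} persist for $j\geq1$, with $2C$ in place of $C$.

Extend the resulting metric smoothly over $E_0$, and denote it again by $g$. It is complete, because $t$ is proper and $|dt|=1$. It has infinite volume, and Theorem \ref{thmLoc} applies to it with $J=\infty$.

If $u$ is a compactly supported function, then the constant $c$ in Theorem \ref{thmLoc}(a) vanishes. Hence $\|u\|_g\leq C\|du\|_g$.

Let $\alpha$ be a smooth compactly supported $1$-form. Write $\alpha=\alpha'+\alpha''$, where $\alpha'$ is the orthogonal projection of $\alpha$ onto the closed $L^2$ forms. Then $\alpha''$ is the primitive of $d\alpha$ of least norm, so Theorem \ref{thmLoc}(b) gives $\|\alpha''\|_g\leq C\|d\alpha\|_g$. Since $\R^3$ is simply connected, Theorem \ref{thmLoc}(a) gives $\alpha'=du$ with $\|u\|_g\leq C\|\alpha'\|_g$. Hence
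\[
\|\alpha'\|_g^2=(\alpha,du)_g=(\delta\alpha,u)_g\leq C\|\delta\alpha\|_g\|\alpha'\|_g .
\]
We conclude that $\|\alpha\|_g^2\leq C(\Delta\alpha,\alpha)_g$.

By completeness, the smooth compactly supported forms are a core for $\Delta$. This proves the theorem for $k=0,1$. The Hodge star gives the cases $k=2,3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take the Riemannian product of the metric of Theorem \ref{thmC} with the flat $\R^{n-3}$. The Hodge Laplacian of a product is the sum of those of its factors. After rescaling, we therefore have a complete metric $g$ on $\R^n$ such that
\begin{equation}\label{gap}
\|dv\|_g^2+\|\delta v\|_g^2\geq\|v\|_g^2
\end{equation}
for all smooth compactly supported forms $v$.

We now shrink $g$ slowly at infinity. Choose a smooth proper function $r\geq0$ with $|dr|_g\leq1$, and set
\[
\varphi=(r+4n)^{-1},\qquad g'=\varphi^2g .
\]
The metric $g'$ is complete, since $\log(r+4n)$ is proper and has $g'$-gradient at most $1$.

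Let $u$ be a smooth compactly supported $k$-form, and let $v=\varphi^{n/2-k-1}u$. The codifferential of $g'$ is $\delta'u=\varphi^{2k-n-2}\delta(\varphi^{n-2k}u)$. Hence
\begin{align*}
\|du\|_{g'}&=\big\|\varphi^{n/2-k-1}\,d\big(\varphi^{-(n/2-k-1)}v\big)\big\|_g,\\
\|\delta'u\|_{g'}&=\big\|\varphi^{-(n/2-k+1)}\,\delta\big(\varphi^{n/2-k+1}v\big)\big\|_g .
\end{align*}
The exponents are at most $n$ in absolute value, and $|d\log\varphi|_g\leq1/(4n)$. These two quantities thus differ from $\|dv\|_g$ and $\|\delta v\|_g$, respectively, by at most $\frac14\|v\|_g$. By \eqref{gap},
\[
\|du\|_{g'}^2+\|\delta'u\|_{g'}^2\geq\tfrac14\|v\|_g^2=\tfrac14\|(r+4n)u\|_{g'}^2 .
\]
This inequality extends to the form domain of the Hodge Laplacian of $g'$, and shows that its kernel is trivial. It also shows that a bounded subset of the form domain has uniformly small $L^2$ norm outside large compact sets. By G\aa rding's inequality and Rellich's theorem, such a subset is precompact in $L^2$. The resolvent is therefore compact.
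\end{proof}

\begin{remark}
We have no control over the curvature or the injectivity radius of these metrics, and we do not claim that they are uniformly contractible. Theorem \ref{thmB} does not address the zero-in-the-spectrum conjecture for universal covers of closed aspherical manifolds.
\end{remark}

\section{The Compact Case: Tanno's Problem}\label{S6}

We will first find metrics on spheres which have large volume and bounded constants $P_k$. We will then transfer them to an arbitrary closed manifold.

\begin{prop}\label{propSph}
For every $n\geq3$ there is a constant $C_n$ such that $S^n$ has smooth metrics of arbitrarily large volume with $P_k\leq C_n$ for all $k$.
\end{prop}

\begin{proof}
We start with $n=3$. Take two copies of the ball $M_J$, with the rough metric of Section \ref{S4}, and identify their last slabs $E_J$ by the isometry $t\mapsto2J+1-t$. The result is $S^3$, with a rough metric whose volume is comparable to $\Vol(E_J)$, and hence to $4^J$.

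We apply Theorem \ref{thmLoc} on both copies. For a function $u$, the two resulting constants $c,c'$ satisfy $\Vol(E_J)|c-c'|^2\leq C\|du\|_g^2$. Hence $P_1\leq C$. For an exact $2$-form, the two resulting primitives differ on $E_J$ by an exact form. We join them as in the proof of Theorem \ref{thmLoc}(b), and obtain $P_2\leq C$. By Corollary \ref{corSm} there is a smooth metric with the same properties, and for it $P_3=P_1$ by \eqref{dual}. Letting $J\to\infty$ proves the case $n=3$.

Now let $n\geq4$, and let $h$ be a smooth metric on $S^{n-1}$ with $P_k\leq C_{n-1}$ for all $k$. Let $\varphi(t)=\min(1,2-|t|)$, and consider
\[
g=dt^2+h_t,\qquad h_t=\varphi(t)^2h,\qquad -2<t<2 .
\]
Near each pole $g$ is comparable to a Euclidean metric in polar coordinates. It is thus a rough metric on $S^n$, and its volume is at least $\Vol(S^{n-1},h)$.

Let $1\leq k\leq(n+1)/2$, and let $\omega=\omega_t+dt\wedge\eta_t$ be a smooth exact $k$-form with $\|\omega\|_g=1$. Choose $a\in[0,1]$ with $\|\omega_a\|_h\leq1$. The form $\omega_a$ is exact, so it has a primitive $\beta$ with $\|\beta\|_h\leq C_{n-1}$. Set
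\[
\alpha_t=\beta+\int_a^t\eta_r\,dr .
\]
On $(k-1)$-forms we have $\|\cdot\|_{h_t}^2=\varphi(t)^{n+1-2k}\|\cdot\|_h^2$, and the exponent is nonnegative. Moreover $\varphi(t)\leq\varphi(r)$ for all $r$ between $a$ and $t$. Hence
\[
\|\alpha_t\|_{h_t}\leq\|\beta\|_h+\int_{-2}^2\|\eta_r\|_{h_r}\,dr\leq C_{n-1}+2 ,
\]
and $\|\alpha\|_g\leq2(C_{n-1}+2)$.

We have $d\alpha=\omega$ away from the poles. Since $\alpha$ is in $L^2$ and points have zero capacity, this equation holds on all of $S^n$. The smooth exact forms are dense among the exact $L^2$ forms, so $P_k(S^n,g)\leq2(C_{n-1}+2)$ for $k\leq(n+1)/2$. We smooth $g$ by Corollary \ref{corSm}, and obtain the remaining degrees from \eqref{dual}.
\end{proof}

The behavior of the spectrum on forms under the collapse of one summand of a connected sum was studied by Ann\'e and Takahashi \cite{AT1}. We only need the following estimate.

\begin{lem}\label{lemSum}
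Let $M^n$ be a closed connected manifold. There is a constant $C_M$ with the following property. For every smooth metric $h$ on $S^n$, there is a smooth metric $g$ on $M$ such that
\[
\Vol(M,g)\geq C_M^{-1}\Vol(S^n,h),\qquad P_k(M,g)\leq C_M\big(1+P_k(S^n,h)\big)
\]
for $1\leq k\leq n-1$, and also for $k=n$ if $M$ is orientable.
\end{lem}

\begin{proof}
In this proof $C$ depends only on $M$. After replacing $h$ by a metric between $h/2$ and $2h$, we may assume that $(S^n,h)$ contains a Euclidean ball $B(4\eps)$, with $\eps\leq1$, which has at most half of the total volume.

Let $U$ be obtained from the Euclidean ball $\overline{B(4)}$ by replacing $B(1)$ with the complement of a ball in $M$. Fix a smooth metric on $U$ which is Euclidean near $\overline{B(4)}\setminus B(1)$. Replace $B(4\eps)\subset S^n$ by the copy $U_\eps$ of $U$ scaled by $\eps$. This defines a metric $g$ on $S^n\#M=M$, and the volume estimate is clear.

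Let $\omega$ be a smooth exact $k$-form on $M$ with $\|\omega\|_g=1$. By scaling, $\omega=d\beta$ on $U_\eps$ with $\|\beta\|_g\leq C\eps$. Let $\chi$ be a cut-off function, supported in the interior of $U_\eps$, which equals $1$ inside the sphere of radius $3\eps$ and satisfies $|d\chi|\leq C/\eps$. Then
\[
\omega'=\omega-d(\chi\beta)
\]
has norm at most $C$ and vanishes inside that sphere. We may thus regard $\omega'$ as a closed form on $S^n$ which vanishes on $B(3\eps)$. It is exact if $k<n$. It is also exact if $k=n$ and $M$ is orientable, since its integral is then zero.

Choose a primitive $\alpha'$ of $\omega'$ on $S^n$ with $\|\alpha'\|_h\leq CP_k(S^n,h)$. It is closed on $B(3\eps)$.

If $k=1$, then $\alpha'$ is constant on this ball, and we extend it over the inserted piece by the same constant. If $k\geq2$, then $\alpha'=d\beta'$ on $B(3\eps)$ with $\|\beta'\|_h\leq C\eps\|\alpha'\|_h$. In this case we subtract $d(\chi'\beta')$ from $\alpha'$, where $\chi'=1$ on $B(2\eps)$, $\chi'$ is supported in $B(3\eps)$, and $|d\chi'|\leq C/\eps$. We then extend by zero.

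In both cases we obtain a primitive $\alpha''$ of $\omega'$ on $M$ with $\|\alpha''\|_g\leq C\|\alpha'\|_h$. The form $\alpha''+\chi\beta$ is the required primitive of $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Proposition \ref{propSph} and Lemma \ref{lemSum}, $M$ has smooth metrics $g_i$ with $\Vol(M,g_i)\to\infty$ and $P_k(M,g_i)\leq P$, where $P$ depends only on $M$. This holds for all $k$ if $M$ is orientable, and for $k\leq n-1$ in general. By \eqref{eig}, we have $\lambda_{1,k}(M,g_i)\geq P^{-2}$ in the degrees stated in the theorem. Rescaling $g_i$ to unit volume multiplies these eigenvalues by $\Vol(M,g_i)^{2/n}$, which tends to infinity.
\end{proof}

\begin{remark}
For nonorientable $M$ our argument does not cover the degrees $n-1$ and $n$. The orientation cover of the metric in Lemma \ref{lemSum} consists of two large spheres joined through a small region, and this produces a small eigenvalue on $n$-forms.
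\end{remark}

\begin{thebibliography}{99}

\bibitem{AT1} C. Ann\'e and J. Takahashi, \emph{$p$-spectrum and collapsing of connected sums}, Trans. Amer. Math. Soc. \textbf{364} (2012), 1711--1735.

\bibitem{AT2} C. Ann\'e and J. Takahashi, \emph{Small eigenvalues of the rough and Hodge Laplacians under fixed volume}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{33} (2024).

\bibitem{Ber} M. Berger, \emph{Sur les premi\`eres valeurs propres des vari\'et\'es riemanniennes}, Compositio Math. \textbf{26} (1973), 129--149.

\bibitem{CL} N. Charalambous and Z. Lu, \emph{The spectrum of the Laplacian on forms}, arXiv:1801.02952 (2018).

\bibitem{CD} B. Colbois and J. Dodziuk, \emph{Riemannian metrics with large $\lambda_1$}, Proc. Amer. Math. Soc. \textbf{122} (1994), 905--906.

\bibitem{Dod} J. Dodziuk, \emph{Eigenvalues of the Laplacian on forms}, Proc. Amer. Math. Soc. \textbf{85} (1982), 437--443.

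\bibitem{DL} H. Donnelly and P. Li, \emph{Pure point spectrum and negative curvature for noncompact manifolds}, Duke Math. J. \textbf{46} (1979), 497--503.

\bibitem{FW} M. Farber and S. Weinberger, \emph{On the zero-in-the-spectrum conjecture}, Ann. of Math. (2) \textbf{154} (2001), 139--154.

\bibitem{GP} G. Gentile and V. Pagliara, \emph{Riemannian metrics with large first eigenvalue on forms of degree $p$}, Proc. Amer. Math. Soc. \textbf{123} (1995), 3855--3858.

\bibitem{Gue} P. Guerini, \emph{Prescription du spectre du laplacien de Hodge--de Rham}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{37} (2004), 270--303.

\bibitem{Her} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{270} (1970), A1645--A1648.

\bibitem{HRS} N. Higson, J. Roe and T. Schick, \emph{Spaces with vanishing $\ell^2$-homology and their fundamental groups (after Farber and Weinberger)}, Geom. Dedicata \textbf{87} (2001), 335--343.

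\bibitem{Lott} J. Lott, \emph{The zero-in-the-spectrum question}, Enseign. Math. (2) \textbf{42} (1996), 341--376.

\bibitem{McG} J. McGowan, \emph{The $p$-spectrum of the Laplacian on compact hyperbolic three manifolds}, Math. Ann. \textbf{297} (1993), 725--745.

\bibitem{RT} P. Raghavan and C. D. Thompson, \emph{Randomized rounding: a technique for provably good algorithms and algorithmic proofs}, Combinatorica \textbf{7} (1987), 365--374.

\bibitem{Sch} G. Schwarz, \emph{Hodge decomposition---a method for solving boundary value problems}, Lecture Notes in Math. \textbf{1607}, Springer, Berlin, 1995.

\bibitem{Tan} S. Tanno, \emph{Geometric expressions of eigen $1$-forms of the Laplacian on spheres}, in Spectra of Riemannian Manifolds, Kaigai Publications, Tokyo, 1983, 115--128.

\bibitem{YY} P. C. Yang and S.-T. Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{7} (1980), 55--63.

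\end{thebibliography}

\end{document}
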